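\documentclass[a4paper]{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathbb P}
\newcommand{\sh}{\partial^{(k)}}

\title{Forbidding a Fixed Set Difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\A$ be a family of $r$-subsets of an $n$-set, no two of which satisfy $|A\setminus B|=k$. For $r\geq 2k-1$ the largest such families are expected to come from Steiner systems, but this has been known, even asymptotically, only when $k$ is a prime power. We prove the expected bound, and characterise equality, for every $k$ and every $n$, provided that $r$ is large in terms of $k$. We also give a stability result and an application to the non-uniform problem of Leader and Long.
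\end{abstract}

\section{Introduction}

Call a family $\A\subset\mathcal P[n]$ \emph{$k$-avoiding} if $|A\setminus B|\neq k$ for all $A,B\in\A$. Leader and Long \cite{LL1} arrived at this condition from a question of Kalai on `tilting' Sperner's theorem. For fixed $k$ they gave examples of size about $n^{-k}\binom{n}{\lfloor n/2\rfloor}$. In \cite{LL2} they showed that this is the right order of magnitude, with an upper bound that is larger by a factor $2+o(1)$ when $k=1$, and by some constant $C_k$ in general.

Behind this lies an older problem. A family $\A\subset[n]^{(r)}$ of $r$-sets is $k$-avoiding precisely when no two of its members meet in exactly $r-k$ points, so finding the largest one is the forbidden intersection problem of Erd\H os and S\'os \cite{Er}. Frankl and F\"uredi \cite{FF85} showed that for large $n$ there are two ranges. If $k\leq r\leq 2k-2$ then it is best to take all sets containing $r-k+1$ given points. (See \cite{EKL,KL,KZ} for more recent work in this range.) If $r\geq 2k-1$ then the maximum has order $n^{r-k}$. What is the constant?

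There is a natural candidate. Take a collection of $(r+k-1)$-sets, any two of which meet in fewer than $r-k$ points, and let $\A$ consist of all their $r$-subsets. Two members of $\A$ then differ in fewer than $k$ points or in more than $k$ points. This suggests that for $r\geq 2k-1$ every $k$-avoiding $\A\subset[n]^{(r)}$ satisfies
\begin{equation}\label{bound}
|\A|\leq \frac{\binom{2k-1}{k}}{\binom rk}\binom{n}{r-k}.
\end{equation}
Frankl \cite{Fr} proved this in 1983 for $k$ prime, and the inequality also holds when $k$ is a prime power (see \cite{FW,FF84}). These proofs use linear algebra modulo a prime, and do not apply to $k=6$. For other values of $k$ even the asymptotic form of (\ref{bound}) has remained unknown; Zakharov \cite{Za} describes it as a major open problem.

We shall prove (\ref{bound}) for every $k$, all $r\geq r_0(k)$ and all $n$, and show that equality occurs only for the families coming from Steiner systems. So for each difference $k$ the Erd\H os--S\'os problem is solved asymptotically, and exactly for infinitely many $n$, apart from finitely many uniformities $r$. We do not reach the whole range $r\geq 2k-1$, and our argument does not supply an explicit $r_0(k)$.

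The proof makes no use of the arithmetic of $k$. It shows, by an entropy argument, that a family which comes close to the bound must contain a positive proportion of the $r$-subsets of some $(r+k-1)$-set. Such pieces can then be removed one at a time.

The restriction on $r$ costs nothing when we return to the whole cube, since there we are free to choose $r$. We deduce that in the theorem of Leader and Long one may take $C_k=2^k(2k-1)!/(k-1)!+o(1)$, which extends their constant $2$ to every $k$.

\section{Forbidding a difference in one layer}

Throughout, $k$ is fixed, $D=\binom{2k-1}{k}$, and all families are finite. When we are dealing with $r$-uniform families, a \emph{block} is a set $K$ of size $r+k-1$, and the family $K^{(r)}$ is a \emph{complete block}. Recall that a Steiner system $S(t,s,n)$ is a family of $s$-subsets of $[n]$ which covers each $t$-subset exactly once.

\begin{thm}\label{main}
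For each $k\in\mathbb N$ there is an $r_0$ such that, whenever $n\geq r\geq r_0$, every $k$-avoiding family $\A\subset[n]^{(r)}$ satisfies (\ref{bound}). Equality holds if and only if $\A$ consists of all $r$-subsets of the blocks of a Steiner system $S(r-k,r+k-1,n)$.
\end{thm}

We obtain this from a statement that does not involve $n$. Write $\sh\A$ for the family of $(r-k)$-sets that lie in some member of $\A$.

\begin{thm}\label{shadow}
For each $k\in\mathbb N$ there are $c>0$ and $r_0$ with the following property. If $r\geq r_0$ and $\A$ is a $k$-avoiding $r$-uniform family, then
\[
\frac{D}{\binom rk}\,|\sh\A|\geq |\A|+c\,|\A\triangle\B|
\]
for some (possibly empty) union $\B$ of complete blocks.
\end{thm}

Without its last term, this is the inequality that Katona \cite{Ka} proved under the much stronger assumption that $|A\setminus B|<k$ for all $A,B\in\A$. The last term says that nearly extremal families are close to unions of complete blocks.

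Most of the work goes into the next lemma, which we prove in Section 3.

\begin{lem}\label{dense}
For each $k\geq 2$ there is an $\alpha>0$ such that the following holds for all sufficiently large $r$. If $\A$ is a non-empty $k$-avoiding $r$-uniform family with
\begin{equation}\label{heavy}
\binom rk|\A|\geq\Big(D-\frac12\Big)|\sh\A|,
\end{equation}
then some block $K$ satisfies $|\A\cap K^{(r)}|\geq\alpha|K^{(r)}|$.
\end{lem}

We also need to know that such a block shares little of its shadow with the rest of the family.

\begin{lem}\label{private}
For each $k\geq2$ there is a constant $C$ such that the following holds for $r\geq 2k^2$. Let $\A$ be a $k$-avoiding $r$-uniform family and let $K$ be a block with $|K^{(r)}\setminus\A|=\delta|K^{(r)}|$. Then all but a proportion at most $(1+C/r)\delta^2$ of the sets in $K^{(r-k)}$ belong to $\sh\A\setminus\sh(\A\setminus K^{(r)})$.
\end{lem}

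\begin{proof}
Let $\mathcal M=\{I\in K^{(k-1)}:K\setminus I\notin\A\}$, so that $\mathcal M$ has density $\delta$ in $K^{(k-1)}$. Say that a set $P\subset K$ with $|P|\leq k-1$ is \emph{dead} if, among the sets $I\in K^{(k-1)}$ containing $P$, a proportion at most $k^2/r$ lie outside $\mathcal M$. Let $\mathcal U$ consist of those $I\in K^{(k-1)}$ that contain a dead set. Members of $\mathcal M$ are dead, so $\mathcal M\subset\mathcal U$. A dead set has at most $2k^2/r$ times as many supersets in $K^{(k-1)}\setminus\mathcal M$ as in $\mathcal M$, and each member of $\mathcal M$ has $2^{k-1}$ subsets. Summing over dead sets gives
\begin{equation}\label{U}
|\mathcal U|\leq(1+2^kk^2/r)|\mathcal M|.
\end{equation}

Call $T\in K^{(r-k)}$ \emph{bad} if it is not in $\sh\A\setminus\sh(\A\setminus K^{(r)})$. We claim that if $T$ is bad then every $(k-1)$-subset of the $(2k-1)$-set $Z=K\setminus T$ is in $\mathcal U$. If $T\notin\sh\A$ then all these subsets are in $\mathcal M$. Otherwise $T\subset B$ for some $B\in\A$ with $B\not\subset K$. Put $J=K\setminus B$, so that $J\subset Z$ and $|J|\geq k$. Since $(K\setminus I)\setminus B=J\setminus I$, every $I\in K^{(k-1)}$ with $|J\setminus I|=k$ is in $\mathcal M$. It follows that each $P\subset J$ with $|J\setminus P|=k$ is dead, because a random $I\supset P$ meets $J\setminus P$ with probability at most $k^2/r$. A $(k-1)$-subset of $Z$ omits at most $k$ points of $J$, so it contains such a $P$. This proves the claim.

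Now choose $T\in K^{(r-k)}$ at random, and then a random pair of disjoint $(k-1)$-subsets of $K\setminus T$. This pair is uniform among the disjoint pairs from $K^{(k-1)}$, and these make up a proportion at least $1-k^2/r$ of all pairs. By the claim and (\ref{U}), the probability that $T$ is bad is at most $(1+2^kk^2/r)^2\delta^2/(1-k^2/r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shadow}]
If $k=1$ then $|\partial^{(1)}\A|=r|\A|$ and we may take $\B=\A$. So let $k\geq2$. Take $\alpha$ and $C$ from Lemmas \ref{dense} and \ref{private}, put $c=\min(\alpha/2,1/(2D))$, and let $r$ be large enough that both lemmas apply and $C/r\leq\alpha/2$. Write
\[
e(\A)=\frac{D}{\binom rk}|\sh\A|-|\A|.
\]
We use induction on $|\A|$. If $\A$ is empty or (\ref{heavy}) fails then $e(\A)\geq|\A|/(2D)$, and we take $\B=\emptyset$.

Otherwise Lemma \ref{dense} gives a block $K$ with $|K^{(r)}\setminus\A|=\delta|K^{(r)}|$, where $\delta\leq1-\alpha$. Let $\A'=\A\setminus K^{(r)}$. Double counting shows that $D|K^{(r-k)}|=\binom rk|K^{(r)}|$, so Lemma \ref{private} gives
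\[
e(\A)-e(\A')\geq\big(1-(1+C/r)\delta^2-(1-\delta)\big)|K^{(r)}|\geq(\alpha-C/r)\delta|K^{(r)}|\geq c\,|K^{(r)}\setminus\A|.
\]
By induction $e(\A')\geq c|\A'\triangle\B'|$ for some union $\B'$ of complete blocks. The family $\B=\B'\cup K^{(r)}$ satisfies $|\A\triangle\B|\leq|\A'\triangle\B'|+|K^{(r)}\setminus\A|$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bound follows from Theorem \ref{shadow}, as $|\sh\A|\leq\binom n{r-k}$. If equality holds then $\A$ is a union of complete blocks and every $(r-k)$-set lies in one of these blocks. Suppose that an $(r-k)$-set $T$ lies in two of them, $K$ and $K'$. Then $K\setminus T$ and $K'\setminus T$ are distinct $(2k-1)$-sets, so they contain disjoint $k$-sets $S$ and $S'$ respectively. The members $T\cup S$ and $T\cup S'$ give a contradiction. Hence the blocks form a Steiner system. Conversely, a Steiner system gives a $k$-avoiding family with equality in (\ref{bound}).
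\end{proof}

We note some consequences, for fixed $k$ and $r\geq r_0(k)$. Keevash \cite{Ke} proved that $S(t,s,n)$ exists whenever $n$ is large and $\binom{s-i}{t-i}$ divides $\binom{n-i}{t-i}$ for all $0\leq i<t$. So the right side of (\ref{bound}) is the exact maximum for infinitely many $n$. R\"odl \cite{Ro} proved that there are always $(1-o(1))\binom nt/\binom st$ sets of size $s$ in $[n]$ which cover no $t$-set twice. So the maximum is asymptotic to
\[
\frac{(2k-1)!}{(k-1)!\,r!}\,n^{r-k}
\]
as $n\to\infty$. Finally, consider the graph on $[n]^{(r)}$ in which $A$ and $B$ are joined when $|A\setminus B|=k$. Zakharov \cite{Za} showed that its chromatic number is at most $(1+o(1))n^k(k-1)!/(2k-1)!$, and Theorem \ref{main} supplies the matching lower bound.

\section{Finding a dense block}

Here we prove Lemma \ref{dense}. By (\ref{heavy}), many members of $\A$ can be changed into other members by exchanging a few points, where the points to be removed can be chosen almost at will. If the incoming points are determined by the original member, we shall find a dense block. If they are not, we shall combine exchanges to produce a difference of exactly $k$.

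Some care is needed in the second case. Take $r$ disjoint pairs, each with one marked point, and consider the transversals that use an even number of marked points. For odd $k\geq3$ this family is $k$-avoiding and has no dense block, although each set in its shadow lies in $2^{k-1}$ members. What excludes such examples is that $D\geq 2^k$ for $k\geq 3$, together with the following result of Frankl and Katona \cite{FK}. The idea of using it to hit an exact intersection size is due to Frankl and F\"uredi \cite{FF85}. We include the short proof for completeness.

\begin{lem}[Frankl and Katona]\label{FKlem}
Let $X_1,\ldots,X_m$ be subsets, not necessarily distinct, of a set $X$ with $|X|<m$. Then $|\bigcap_{t\in J}X_t|=|J|-1$ for some non-empty $J\subset[m]$.
\end{lem}

\begin{proof}
We show by induction on $|X|$ that if there is no such $J$ then $m\leq|X|$. No $X_t$ is empty. Let $d(v)$ be the number of $t$ with $v\in X_t$. If $v\in X_t$, then the $d(v)-1$ sets $(X_u\cap X_t)\setminus\{v\}$ with $u\neq t$ and $v\in X_u$ are subsets of $X_t\setminus\{v\}$ for which again there is no such $J$. Hence $d(v)\leq|X_t|$. Summing over the pairs $(v,t)$ with $v\in X_t$ gives $m=\sum1/|X_t|\leq\sum1/d(v)\leq|X|$.
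\end{proof}

Suppose from now on that Lemma \ref{dense} is false for some $k\geq 2$. Then for infinitely many $r$ there is a non-empty $k$-avoiding $r$-uniform family $\A=\A(r)$ satisfying (\ref{heavy}), such that
\begin{equation}\label{sparse}
\max_K|\A\cap K^{(r)}|=o(r^{k-1}),
\end{equation}
the maximum being over all blocks. In this section a \emph{random variable} means a sequence of finitely valued random variables, one for each $r$ in an infinite set of such $r$. Functions of random variables may depend on $r$, and asymptotic notation refers to $r\to\infty$. The lengths of tuples and the sets that index them do not depend on $r$. A \emph{random member} is a random variable with values in $\A$. For a tuple $x$ we write $x_J=(x_t)_{t\in J}$, and we use the same notation for the underlying set. We write $H$ for entropy, with natural logarithms.

A \emph{refinement} of $X$ is a random variable $X^*$, defined for infinitely many of the $r$ for which $X$ is defined, such that $\PP(X^*=a)\leq C\,\PP(X=a)$ for some $C$ independent of $a$ and $r$. This depends only on the two distributions, and a refinement of a refinement is a refinement. Conditioning on an event of probability bounded away from $0$ is an example. Any refinement of $X$ extends to a refinement of a pair $(X,Y)$, by keeping the conditional distribution of $Y$ given $X$. We usually keep the same names for our variables after refining.

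A random point $z$ is \emph{fresh over} a random variable $W$ if $\PP(z=g(W))\to0$ for every function $g$. A random set or tuple $Z$ of fixed size is fresh over $W$ if $\PP(g(W)\in Z)\to0$ for every $g$, or equivalently if each of its points is fresh over $W$. The following facts are immediate.
\begin{itemize}
\item[(F1)] Being fresh over $W$, and being a function of $W$, both survive refinement. If $z$ is not fresh over $W$ then some refinement makes it a function of $W$.
\item[(F2)] If $Z$ is fresh over $W$, and $Z$ and $W'$ are conditionally independent given $W$, then $Z$ is fresh over $(W,W')$. So with probability $1-o(1)$ it avoids any given set of bounded size that is a function of $(W,W')$.
\end{itemize}

Now let $x=(x_1,\ldots,x_j)$ be a random tuple of points of a random member $A$, where $A$ is a function of $W$. Then $H(x\mid W)\leq j\log r$. We say that $x$ is \emph{generic over} $W$ if
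\[
H(x\mid W)\geq j\log r-O(1).
\]
We use the same word for random $j$-subsets of $A$, since ordering such a set adds at most $\log j!$ to its entropy.
\begin{itemize}
\item[(G1)] Being generic over $W$ survives refinement.
\item[(G2)] If $x$ is generic over $W$ and $I,J\subset[j]$ are disjoint, then $x_J$ is both generic and fresh over $(W,x_I)$.
\end{itemize}
To see (G1), write the original distribution as a mixture of the refined one, with weight $p=1/C$, and some other distribution. If $H^*$ denotes entropy after refining, then
\[
H(x\mid W)\leq\log2+pH^*(x\mid W)+(1-p)j\log r,
\]
as required. In (G2), genericity follows from the chain rule. If some $x_t$ with $t\in J$ were not fresh over $(W,x_I)$, then a refinement would reduce its conditional entropy to $0$, contradicting (G1).

Our next lemma says that the dependence of other points on a generic tuple is governed by a bipartite graph. It plays the part that F\"uredi's lemma on homogeneous subfamilies \cite{Fu} plays in the delta-system method.

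\begin{lem}\label{depend}
Let $A$ be a random member. Let $x=(x_1,\ldots,x_j)$ consist of distinct points of $A$ and be generic over $A$, and let $y=(y_1,\ldots,y_m)$ consist of distinct random points outside $A$. Put $W_J=(A,x_{[j]\setminus J})$. After a refinement, there are fixed sets $N(1),\ldots,N(j)\subset[m]$ such that, for every non-empty $J\subset[j]$, the point $y_i$ is fresh over $W_J$ if $i\in N(J)=\bigcup_{t\in J}N(t)$, and is a function of $W_J$ otherwise.
\end{lem}

\begin{proof}
By (F1) we may assume that, for each $i$ and $J$, the point $y_i$ is either fresh over $W_J$ or a function of $W_J$. Let $N(t)$ be the set of $i$ for which $y_i$ is fresh over $W_{\{t\}}$. If $i\in N(J)$ then certainly $y_i$ is fresh over $W_J$.

For the converse it is enough to show that if $J$ and $J'$ are disjoint, and $y_i$ is a function of $W_J$ and also of $W_{J'}$, then it is a function of $W=W_{J\cup J'}$. Given $W$, each of $x_J$ and $x_{J'}$ determines $y_i$. Hence
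\[
H(y_i\mid W)\leq H(x_J\mid W)-H(x_J\mid W,x_{J'})=O(1)
\]
by (G2). By Jensen's inequality, the most likely value of $y_i$ given $W$ is the true one with probability at least $e^{-H(y_i\mid W)}$. So $y_i$ is not fresh over $W$, and is therefore a function of $W$.
\end{proof}

In this situation, to \emph{resample at} a non-empty set $J$ is to take a copy $(x',y')$ of $(x,y)$, conditionally independent of it given $W_J$. The two copies agree outside $x_J$ and $y_{N(J)}$. Moreover $x'_J$ is generic over $(A,x,y)$, and by (F2) both $x'_J$ and $y'_{N(J)}$ are fresh over $(A,x,y)$. The same holds with the two copies interchanged. In particular, with probability $1-o(1)$ we have
\[
x_J\cap x'_J=\emptyset\quad\text{and}\quad y_{N(J)}\cap y'_{N(J)}=\emptyset.
\]
We always condition on this event. By (F1) and (G1), this preserves all statements of freshness and genericity. If $P,Q\subset[m]$, and $B=(A\setminus x)\cup y_P$ and $C'=(A\setminus x')\cup y'_Q$, then
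\begin{equation}\label{diff}
B\setminus C'=x'_J\cup y_{P\setminus Q}\cup y_{P\cap Q\cap N(J)}.
\end{equation}

For $j\geq1$, a \emph{move} of length $j$ is a pair $(A,B)$ of random members with $|A\setminus B|=j$, such that $A\setminus B$ is generic over $A$ and $B\setminus A$ is generic over $B$. The move is \emph{free} if, in addition, $B\setminus A$ is fresh over $A$ and $A\setminus B$ is fresh over $B$.

\begin{lem}\label{submove}
Let $(A,B)$ be a move of length $j$, let $x$ list $A\setminus B$ and $y$ list $B\setminus A$, and refine as in Lemma \ref{depend}. For each non-empty $J\subset[j]$ there is a move of length $|J|+|N(J)|$ whose ends are both refinements of $B$. If $x_J$ is fresh over $B$ then this move is free.
\end{lem}

\begin{proof}
Resample at $J$ and put $B'=(A\setminus x')\cup y'$. Then
\[
B\setminus B'=x'_J\cup y_{N(J)}\quad\text{and}\quad B'\setminus B=x_J\cup y'_{N(J)}.
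\]
The first of these sets is generic over $B$, because
\[
H(y_{N(J)},x'_J\mid B)\geq H(y_{N(J)}\mid B)+H(x'_J\mid A,x,y)\geq(|N(J)|+|J|)\log r-O(1).
\]
The second is fresh over $B$ if $x_J$ is, because $y'_{N(J)}$ is fresh over $(A,x,y)$. The corresponding statements over $B'$ follow by symmetry.
\end{proof}

For a random member $A$, let $\Sigma(A)$ be the set of $s\in[k]$ for which there is a free move of length $s$ whose ends are both refinements of $A$. Of course $k\notin\Sigma(A)$. Refining $A$ can only shrink $\Sigma(A)$, and we call $A$ \emph{settled} if no refinement makes it smaller. Every random member has a settled refinement, and being settled survives refinement.

Say that $A$ \emph{sees} an integer $d\geq0$ if there is a pair $(A^*,B)$ of random members with $|A^*\setminus B|=d$, where $A^*$ is a refinement of $A$. Every random member sees $0$, and none sees $k$.

\begin{lem}\label{steps}
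Let $A$ be settled, with $\Sigma(A)\neq\emptyset$, and let $f=\min\Sigma(A)$. Then
\begin{itemize}
\item[(i)] $A$ sees no $d\leq k$ with $d\equiv k\pmod f$;
\item[(ii)] $A$ does not see $1$.
\end{itemize}
\end{lem}

\begin{proof}
For (i) it suffices to show that if $A$ sees $d$ then it sees $d+f$. Let $(A^*,B)$ witness that $A$ sees $d$. As $A$ is settled, $f\in\Sigma(A^*)$, so there is a free move $(A^{**},C)$ of length $f$ whose ends are refinements of $A^*$. Refine the pair $(A^*,B)$ so that $A^*$ has the distribution of $A^{**}$. We may then identify $A^*$ with $A^{**}$, taking $B$ and $C$ to be conditionally independent given $A^*$.

The set $A^*\setminus C$ is fresh over $A^*$ by (G2), and $C\setminus A^*$ is fresh over $A^*$ since the move is free. By (F2), with probability $1-o(1)$ the sets $A^*\triangle C$ and $A^*\triangle B$ are disjoint, and then $|C\setminus B|=d+f$. After conditioning on this event $C$ is still a refinement of $A$, so $A$ sees $d+f$.

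For (ii), suppose that $A$ sees $1$. Since it also sees $0$, part (i) shows that $k\equiv s\pmod f$ for some $s$ with $2\leq s\leq f-1$. As $k>f$, we have $f+s\leq k$. Take a free move of length $f$ whose ends are refinements of $A$, and apply Lemma \ref{submove} to it. Freeness gives $N([f])=[f]$. For each $t$ we obtain a free move of length $1+|N(t)|\leq f+1\leq k$, so the minimality of $f$ gives $|N(t)|\geq f-1$. Hence some two of the sets $N(t)$ cover $[f]$, and there is a $J$ with $|J|=s$ and $N(J)=[f]$. Lemma \ref{submove} now shows that $A$ sees $f+s$, contrary to (i).
\end{proof}

\begin{proof}[Proof of Lemma \ref{dense}]
For each $T\in\sh\A$, divide the members containing $T$ into ordered groups of size $D$, leaving at most $D-1$ over. By (\ref{heavy}), the total number of groups is at least
\[
\frac1D\Big(\binom rk|\A|-(D-1)|\sh\A|\Big)\geq\frac{\binom rk|\A|}{D(2D-1)}.
\]
Choose a group $(T;A_1,\ldots,A_D)$ uniformly at random. For each $a$ the pair $(T,A_a)$ determines the group, and $H(A_a)\leq\log|\A|$. So $A_a\setminus T$ is generic over $A_a$.

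The sets $A_a\setminus T$ can intersect in only boundedly many patterns. After refining, we therefore have fixed distinct $k$-sets $S_1,\ldots,S_D$, with union $V$ say, and distinct random points $z_v\notin T$ for $v\in V$, such that $A_a=T\cup z_{S_a}$. For $a\neq b$ the pair $(A_a,A_b)$ is a move of length $d_{ab}=|S_a\setminus S_b|$, and $d_{ab}\leq k-1$ since $\A$ is $k$-avoiding. Refining further, we may assume that each $A_a$ is settled, and that for $v\notin S_a$ the point $z_v$ is either fresh over $A_a$ or a function of $A_a$.

Call an ordered pair $(a,b)$ with $a\neq b$ \emph{rigid} if $z_v$ is a function of $A_a$ for every $v\in S_b\setminus S_a$. We make two observations.
\begin{itemize}
\item[(a)] If $(a,b)$ is not rigid then $\Sigma(A_a)$ has an element that is at most $d_{ab}+1$. Indeed, apply Lemma \ref{submove} to the move $(A_b,A_a)$ with $J=\{t\}$, where $x_t$ is a point of $A_b\setminus A_a$ that is fresh over $A_a$. This gives a free move of length at most $d_{ab}+1\leq k$.
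\item[(b)] If $(a,b)$ is rigid then $\Sigma(A_b)=\emptyset$. Indeed, for the move $(A_a,A_b)$ all the sets $N(t)$ are empty. So $A_b$ sees $1$ by Lemma \ref{submove}, and Lemma \ref{steps}(ii) applies.
\end{itemize}
Suppose that some pair $(a,b)$ is rigid. By (b) and (a), every pair $(b,c)$ is rigid. By (b), all the sets $\Sigma(A_c)$ are then empty, and by (a) every pair is rigid. So there are just two cases.

\medskip
\noindent\emph{Case 1: every pair is rigid.} Let $L=T\cup z_V$. Given $v\in V$, choose $a$ with $v\in S_a$. All the points $z_u$ with $u\notin S_a$ are functions of $A_a$, so $(L,z_{V\setminus\{v\}})$ is a function of $(A_a,z_{S_a\setminus\{v\}})$. By (G2),
\[
H(z_v\mid L,z_{V\setminus\{v\}})\geq\log r-O(1).
\]
Since $V$ has at least $D$ subsets of size $k$, we have $|V|\geq2k-1$. Choose $Q\subset V\setminus S_1$ with $|Q|=k-1$. The block $K=A_1\cup z_Q$ is a function of $(L,z_{V\setminus Q})$, so the chain rule gives
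\[
H(z_Q\mid K)\geq\sum_{v\in Q}H(z_v\mid L,z_{V\setminus\{v\}})\geq(k-1)\log r-O(1).
\]
However, $K\setminus z_Q=A_1\in\A$. By (\ref{sparse}), there are only $o(r^{k-1})$ possible values of $z_Q$ once $K$ is given. This is a contradiction.

\medskip
\noindent\emph{Case 2: no pair is rigid.} By (a), each $\Sigma(A_a)$ is non-empty. It does not contain $k$, and it does not contain $1$, by Lemma \ref{steps}(i) with $d=0$. Thus $k\geq3$, and so $D\geq2^k$. The $D-1$ sets $S_1\setminus S_b$ with $b\neq1$ are non-empty proper subsets of $S_1$, so two of them coincide, say $S_1\setminus S_b=S_1\setminus S_c$. Writing $A=A_1$, $B=A_b$ and $C=A_c$, we have
\[
B=(A\setminus x)\cup y_P\quad\text{and}\quad C=(A\setminus x)\cup y_Q.
\]
Here $x=(x_1,\ldots,x_j)$ is generic over $A$, the tuple $y$ lists $(B\cup C)\setminus A$, and $P$ and $Q$ are fixed sets of size $j\leq k-1$. Put $d=d_{bc}=|P\setminus Q|$ and $U=P\cap Q$, so that $|U|=j-d$.

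Refine as in Lemma \ref{depend}. Resampling at $J$ and using (\ref{diff}), we find that $B$ sees
\begin{equation}\label{seen}
|J|+d+|U\cap N(J)|
\end{equation}
for every non-empty $J\subset[j]$. Let $1\leq s\leq d$, and form $X$ by adding $s-1$ new elements to $U$, so that $|X|=j-d+s-1<j$. Lemma \ref{FKlem}, applied to the sets $X_t=X\setminus(U\cap N(t))$ for $t\in[j]$, gives a non-empty $J$ with
\[
j-d+s-1-|U\cap N(J)|=|J|-1.
\]
For this $J$ the number (\ref{seen}) equals $j+s$. Since also $|B\setminus A|=j$, the member $B$ sees all of $j,j+1,\ldots,j+d$.

By (a), applied to the pair $(b,c)$, we have $f=\min\Sigma(B)\leq d+1$. So $B$ sees the least integer that is at least $j$ and congruent to $k$ modulo $f$. This integer is at most $k$, which contradicts Lemma \ref{steps}(i).
\end{proof}

\section{Forbidding a difference in the whole cube}

We now allow sets of all sizes. For $k=1$ the following is the bound of Leader and Long \cite{LL2}.

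\begin{thm}\label{cube}
Let $k\in\mathbb N$ be fixed. If $\A\subset\mathcal P[n]$ is $k$-avoiding then
\[
|\A|\leq\Big(\frac{2^k(2k-1)!}{(k-1)!}+o(1)\Big)\frac1{n^k}\binom n{\lfloor n/2\rfloor}.
\]
\end{thm}

As in \cite{LL1,LL2}, we average over a random ordering of the ground set.

\begin{proof}
By the Chernoff bound we may discard the sets whose size differs from $n/2$ by more than $n^{2/3}$. Let $\A_i=\A\cap[n]^{(i)}$ and $\mu=\sum_i|\A_i|/\binom ni$, so that $|\A|\leq\mu\binom n{\lfloor n/2\rfloor}$. Let $X$ be the number of initial segments of a random ordering of $[n]$ that belong to $\A$. Then
\[
\mu=\mathbb EX\leq\PP(X\geq1)+\mathbb E\binom X2.
\]

To bound the first term, fix $r=r_0(k)$ and put $m=\lfloor n/2-n^{2/3}\rfloor$. Choose a random $m$-set $Y$, a random ordering $a_1,\ldots,a_{n-m}$ of its complement, and a random $F\in Y^{(r)}$. We obtain a uniformly random ordering of $[n]$ by listing $F$ in random order, then the $a_i$, and then $Y\setminus F$ in random order. For large $n$, any initial segment that belongs to $\A$ has the form $F\cup\{a_1,\ldots,a_i\}$. For $i\leq i'$ we have
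\[
(F\cup\{a_1,\ldots,a_i\})\setminus(F'\cup\{a_1,\ldots,a_{i'}\})=F\setminus F'.
\]
So, once $Y$ and the $a_i$ are chosen, the sets $F$ that give $X\geq1$ form a $k$-avoiding family. By Theorem \ref{main},
\[
\PP(X\geq1)\leq\frac{D}{\binom{m-r+k}{k}}=\Big(\frac{2^k(2k-1)!}{(k-1)!}+o(1)\Big)\frac1{n^k}.
\]

It remains to show that $\mathbb E\binom X2=o(\mu)$. A pair $A\subset B$ with $A\in\A_i$ and $B\in\A_{i+g}$ contributes $\binom ni^{-1}\binom{n-i}g^{-1}$ to this expectation, and here $1\leq g\leq2n^{2/3}$.

Suppose first that $g\geq k$, and fix $A$. Outside $A$, choose at random a set $G$ of size $g-k$ and $\lfloor n/(3k)\rfloor$ sets $E_t$ of size $k$, all disjoint. At most one of the sets $A\cup G\cup E_t$ is in $\A$. So $\A$ contains a proportion $O(1/n)$ of the supersets of $A$ of size $i+g$. Summing over $A$ and $g$, these pairs contribute $O(n^{-1/3}\mu)$.

Now suppose that $g<k$. Form a bipartite graph by joining each $B\in\A_{i+g}$ to all its subsets of size $i+g-1$. This graph has no subgraph of minimum degree greater than $k$. Indeed, in such a subgraph we could start at a member $B_0$ and, $k$ times in succession, delete a point of $B_0$ and add a point outside $B_0$, ending at a member $B$ with $|B_0\setminus B|=k$. Hence the edges can be oriented so that all outdegrees are at most $k$.

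Each pair $A\subset B$ extends to a triple $A\subseteq C\subset B$ with $|C|=|B|-1$. Count these triples starting from $A$ if the edge $CB$ points to $B$, and starting from $B$ otherwise. This shows that there are at most $kn^{g-1}(|\A_i|+|\A_{i+g}|)$ pairs. As $\binom ni=(1+o(1))\binom n{i+g}$ in our range, the pairs with $g<k$ contribute $O(\mu/n)$ in total.
\end{proof}

We do not claim that the constant in Theorem \ref{cube} is sharp. In the uniform problem, what remains is the range $2k-1\leq r<r_0(k)$ when $k$ is not a prime power. Summing over the links of points shows that if $D|\sh\A|\geq\binom rk|\A|$ holds for all $k$-avoiding families of one uniformity $r$, then the corresponding inequality holds for $r+1$. So the whole range would follow from the case $r=2k-1$, which is the shadow form of the problem described in the Introduction (compare \cite{Fr,FF84}).

\begin{conjecture}
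For every $k$, each $k$-avoiding family $\A$ of $(2k-1)$-sets satisfies $|\sh\A|\geq|\A|$.
\end{conjecture}

Our method needs each point of a generic tuple to have many possible values, so this case appears to require a different idea.

\end{document}
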